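\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{\mathbf p}
\newcommand{\dd}{\mathfrak d}
\newcommand{\TT}{\mathcal T}
\newcommand{\ind}{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[De-wetting in the thin-film equation]{De-wetting of positive films and splitting of droplets in the thin-film equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the thin-film equation $h_t+(h^nh_{xxx})_x=0$ with zero contact angle. For $n\ge\frac32$ the wetted region is known not to shrink. For $n<\frac32$ there are receding traveling waves. Gnann, Ibrahim, and Masmoudi proved their stability for $n=1$, among solutions that have a contact line from the start, and suggested that such waves should be able to tear a positive film apart.

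\medskip

We prove that this happens for every $1\le n<\frac32$. For an open set of strictly positive initial data, every weak solution satisfying the local energy inequality vanishes on a whole interval at later times. This dry interval is bordered by a receding $C^1$ contact line, at which the solution has the expansion of a traveling wave. In particular, a connected droplet can split into arbitrarily many separate droplets. The proof is an improvement-of-flatness iteration for a relative energy in which the liquid left behind the front is counted by its mass.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of results}

\subsection{The thin-film equation and its weak solutions}
We study
\begin{equation}\label{tfe}
h_t+(h^nh_{xxx})_x=0\quad\mbox{for}\quad t>0,\ x\in\T,
\end{equation}
where $\T$ is a circle of arbitrary length and $h\ge0$ is the thickness of a viscous film. The exponent $n=1$ corresponds to Darcy flow in a Hele-Shaw cell. Smooth positive data have a unique smooth solution as long as it stays positive. After that time uniqueness is not available in general (cf.~\cite{BBD,TC}), so we prove statements about all solutions in the following class. Its name is borrowed from \cite{CKN}.

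\begin{definition}
A continuous function $h\ge0$ in $L^\infty(0,\infty;H^1(\T))\cap L^2_{\rm loc}([0,\infty);H^2(\T))$, smooth in $\{h>0,\,t>0\}$, is a \emph{suitable solution} if $\iint_{\{h>0\}}h^nh_{xxx}^2<\infty$, the flux $J:=\ind_{\{h>0\}}h^nh_{xxx}$ satisfies $h_t+J_x=0$ in distributions, and
\begin{equation}\label{lei}
\Big[\frac12\int\omega h_x^2\Big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\Big(\frac12\omega_th_x^2-J\,(\omega h_x)_{xx}\Big)
\end{equation}
for all smooth $\omega\ge0$, all $t_2>t_1$, and all $t_1$ in a set of full measure containing $0$. We call these $t_1$ \emph{starting times}.
\end{definition}

The $H^2$-regularity encodes the zero contact angle. For $1\le n<2$ and nonnegative data in $H^1$, the usual solutions of \cite{BF,BBD,BP} are suitable. Indeed, they are uniform limits of positive solutions for a regularized mobility $\le h^n$. These approximations satisfy \eqref{lei} with equality and are bounded in $L^\infty H^1\cap L^2H^2$, so their first derivatives converge strongly in $L^2$. On $\{h>\delta\}$ they are bounded in $L^2H^3$, so that second derivatives converge strongly there. On $\{h\le\delta\}$ the terms containing $\omega_x$ or $\omega_{xx}$ are $O(\delta^{n/2})$. The remaining terms are lower semicontinuous.

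\subsection{Receding traveling waves}
From now on
\[
1\le n<\tfrac32,\qquad \beta:=3-2n\in(0,1],\qquad z:=1+\beta,\qquad c_\beta:=\frac1{\beta(1+\beta)(2+\beta)}.
\]
The ansatz $h=H(x-Vt)$ leads to $H'''=VH^{1-n}$ (cf.~\cite{BKO}). For $\kappa,V>0$ this equation has a solution
\begin{equation}\label{tw}
H_{\kappa,V}(y)=\kappa y^2+c_\beta\kappa^{1-n}Vy^{2+\beta}+O(y^{2+2\beta})\quad\mbox{as}\quad y\searrow0,
\end{equation}
see \S\ref{sec:approx}. The liquid occupies $\{x>Vt\}$, so the wave uncovers the substrate. For $n=1$ it is the wave $\kappa y^2+\frac V6y^3$ of \cite{GIM}. Since $\beta\ne0$, the scaling symmetries of \eqref{tfe} allow us to normalize $\kappa=V=1$.

Now let the substrate behind the wave carry a very thin film. The classical Landau--Levich picture \cite{LL} suggests that the meniscus recedes and leaves a film behind. Formally, the thickness $b$ of this film obeys $b^{n-3/2}\sim V\kappa^{-3/2}$. For $n<\frac32$ this relation cannot hold with $b$ small, and one may guess that the film is torn instead.

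\subsection{Comparison to works on rupture and contact-line motion}
Beretta, Bertsch, and Dal Passo \cite{BBD} proved loss of positivity for $0<n<\frac12$. They also showed that, for $n\ge\frac32$, the support of the solutions obtained by positive approximation never shrinks (see also \cite{BP}). For $n=1$, finite-time pinch-off has been studied numerically and formally in \cite{DGKZ,ABB,DDF}, and pinch-off in finite or infinite time under pressure boundary conditions is proved in \cite{CENV}. The recent preprint \cite{Rup} constructs solutions that touch down at a single point for $0<n<1$.

Touchdown at a point does not change the support of $h$, and it does not exclude that the film heals afterwards. The classical free boundary theory \cite{GKO,John,GIM,GW}, on the other hand, follows a contact line that is present initially. In \cite[\S1.2.3]{GIM} it is suggested that two receding waves moving apart should, after a positive perturbation, lead to a topological change of the support. To our knowledge, no positive solution of \eqref{tfe} with $n\ge1$ has previously been shown to develop a dry interval.

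\subsection{Outline and statement of results}
We call $h_*\in H^1(\T)$, $h_*\ge0$, a \emph{receding profile} with parameters $\kappa_*,V_*>0$ if
\begin{itemize}
\item its zero set is a nonempty finite union of disjoint closed intervals of positive length, the \emph{gaps},
\item it is smooth where it is positive,
\item $h_*=H_{\kappa_*,V_*}(\operatorname{dist}(\cdot,\{h_*=0\}))$ near the gaps.
\end{itemize}

\begin{theorem}\label{th:main}
Let $1\le n<\frac32$, let $h_*$ be a receding profile, and let $T>0$. There exist $\eps_0,d_*>0$ and $0<T_1<T_2<T$ with the following property. Let $h$ be any suitable solution with $\|h(0)-h_*\|_{H^1}\le\eps_0$, and let $x_0$ be the right end point of a gap. Then there is $s\in C^1([T_1,T_2])$ with $|s(t)-x_0|\le2V_*t$ and $\frac12V_*\le\dot s\le2V_*$ such that for all $t\in[T_1,T_2]$:
\begin{enumerate}
\item[(a)] $h(t,x)=0$ for $s(t)-d_*\le x\le s(t)$;
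\item[(b)] for some $\kappa(t)\in[\frac12\kappa_*,2\kappa_*]$,
\[
h(t,s(t)+y)=\kappa(t)y^2+c_\beta\kappa(t)^{1-n}\dot s(t)\,y^{2+\beta}+O(y^{2+2\beta})\quad\mbox{as}\quad y\searrow0.
\]
\end{enumerate}
The mirror image of this statement holds at the left end points.
\end{theorem}

The theorem applies in particular to smooth and strictly positive data.

\begin{corollary}\label{cor:main}
Let $1\le n<\frac32$ and $T>0$.
\begin{enumerate}
\item[(a)] Let $f\in H^1(\T)$ be nonnegative and have a zero. Every $H^1$-neighborhood of $f$ contains a nonempty open set of strictly positive data for which every suitable solution vanishes on a space-time open set before time $T$.
\item[(b)] For every $m\ge2$ there are data whose positivity set is a single interval, such that the support of every suitable solution has at least $m$ components at some time before $T$.
\end{enumerate}
\end{corollary}

\begin{remark}
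By the result of \cite{BBD} quoted above, the upper bound $n<\frac32$ is sharp. We do not treat $n<1$; the main obstacle is Lemma~\ref{lem:flux}. The gaps of $h_*$ may be arbitrarily short, but Theorem~\ref{th:main} does not cover two waves whose contact points coincide initially. For that configuration we obtain Corollary~\ref{cor:main}(a).
\end{remark}

In \S\ref{sec:lin} we construct a finite-dimensional family of approximate solutions with a contact line, and show that its tangent space describes solutions of the linearized equation to high order. In \S\ref{sec:nonlin} we measure the distance of $h$ from this family by a relative energy. Relative energies for capillary fluids go back at least to \cite{GLT}. Here the energy also contains the mass of the \emph{residual film} behind the reference contact line, weighted by the curvature at that line. We prove by a compactness argument in the manner of De Giorgi and Campanato that it decays like a high power of the length scale.

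The difficulty is that the residual film is almost immobile, so parabolic smoothing does not reduce it. Two observations replace smoothing. First, for $n<\frac32$ the thickness of the neck joining the film to the meniscus is controlled by the dissipation (Lemma~\ref{lem:neck}), so that little new film is deposited. Second, the old film cannot follow the receding front (Lemma~\ref{lem:sweep}). In the limit of small scales the front detaches exactly.

\subsection{Notation and auxiliary facts}
We write $f\lesssim g$ if $f\le Cg$ with $C$ depending only on $n$, unless stated otherwise. Integrands containing $h_{xxx}$ or negative powers of $h$ are set to zero on $\{h=0\}$.

Fix $0<\lambda<\frac1{100}$, with $\lambda<\frac{(n-1)\beta}{200}$ if $n>1$, such that
\[
\gamma:=\frac{3\beta}{2(n-1+\lambda)}\notin S:=\{jz,\ jz-1:\ j\in\mathbb N_0\}.
\]
Let $\gamma'$ be the smallest element of $S$ above $\gamma$. Then
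\begin{equation}\label{exponents}
n-1+\lambda<\tfrac12,\qquad\gamma>3\beta,\qquad q:=\frac{3+2\gamma}z>\frac6n-1.
\end{equation}
The last inequality is equivalent to $(8-n)\lambda<(2-n)(4-n)$.

Let $h\ge0$ be an $H^2$-function on an interval $U$, smooth where it is positive, with $D_U:=\int_Uh^nh_{xxx}^2<\infty$. We use Bernis' inequalities \cite{B}, valid for $\frac12<n<3$, in their localized form (cf.~\cite{HS}). If $U$ consists of three consecutive intervals $U_-,U',U_+$, then
\begin{equation}\label{bernis}
\int_{U'}\big(h^{n-4}h_x^6+h^{n-1}|h_{xx}|^3\big)\lesssim D_U+\sum_\pm|U_\pm|^{-5}\sup_{U_\pm}h^{n+2}.
\end{equation}
Suppose that all three intervals have length comparable to $\delta$, and that $|\omega_x|\lesssim\delta^{-1}$ and $|\omega_{xx}|\lesssim\delta^{-2}$. Then H\"older's inequality and \eqref{bernis} give
\begin{equation}\label{cut}
\int_{U'}|J|\big(|\omega_xh_{xx}|+|\omega_{xx}h_x|\big)\lesssim(D_U+Z)^{5/6}Z^{1/6},\qquad Z:=\delta^{-5}\sup_Uh^{n+2}.
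\end{equation}
Finally, the stress $\sigma[h]:=hh_{xx}-\frac12h_x^2$, extended by zero to $\{h=0\}$, is absolutely continuous, with
\begin{equation}\label{stress}
\sigma[h]_x=hh_{xxx},\qquad\int_U|hh_{xxx}|\le D_U^{1/2}\Big(\int_Uh^{2-n}\Big)^{1/2}.
\end{equation}
Indeed, \eqref{stress} shows that $\sigma[h]$ has a limit at each end of a positivity interval. At a zero of $h$, a nonzero limit would force $|h_{xx}|\gtrsim h^{-1}\notin L^2$.

\section{Linear theory}\label{sec:lin}

\subsection{Approximate solutions}\label{sec:approx}
Let $If(y):=\int_0^yf$. In the moving coordinate $y=x-a(t)$, a solution without flux through $y=0$ satisfies $H^nH_{yyy}=\dot aH-I\partial_tH$, where $\partial_t$ is taken at fixed $y$. We regard the position $a(t)$ and the coefficient $\kappa(t)$ of $y^2$ as given, and iterate:
\begin{equation}\label{picard}
H_0=\kappa y^2,\qquad H_{j+1}=\kappa y^2+I^3\big[H_j^{-n}(\dot aH_j-I\partial_tH_j)\big].
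\end{equation}
Let $m_0$ be the largest integer with $m_0z<1+\gamma$, and fix $N>m_0$ with $\beta N>2\gamma$. A \emph{parameter} $\pp=(a,\kappa)$ is a pair of polynomials in $t-t_0$ of degree at most $m_0$. By $|\pp|$ we denote the largest modulus of a coefficient of $\dot a-1$ or $\kappa-1$. For $y>0$ put
\[
H=H[\pp]:=H_N,\qquad J_H:=\dot aH-I\partial_tH,\qquad r:=J_H-H^nH_{yyy},
\]
and extend these functions by zero to $y\le0$. In fixed coordinates, $H_t+(J_H)_x=0$ holds exactly. The construction commutes with the scaling $h\mapsto R^{-2}h(t_0+R^zt,\,a(t_0)+Rx)$ of \eqref{tfe}.

For $\kappa_0>0$ and polynomials $\alpha(t),\mu(t)$ of degree at most $m_0$ we define
\[
\TT:=-\kappa_0^{-n}I^3y^{-2n}I\partial_t,\qquad P[\alpha,\mu]:=\sum_{j\ge0}\TT^j\big(-2\kappa_0\alpha y+\mu y^2\big).
\]
The operator $\TT^j$ maps $A(t)y^i$ to a multiple of $A^{(j)}(t)y^{i+jz}$, so the sum is finite.

\begin{lemma}\label{lem:approx}
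\emph{(a)} If $|\pp|\le\frac13$ and $|t-t_0|$ and $y>0$ are small, then $\dot a,\kappa\in[\frac12,2]$ and
\begin{gather*}
H=\kappa y^2+c_\beta\kappa^{1-n}\dot a\,y^{2+\beta}+O(y^{2+2\beta}),\qquad|H_{yyy}|\lesssim y^{\beta-1},\qquad|\partial_tH_{yy}|\lesssim1,\\
|\partial_y^i(J_H-\dot aH)|\lesssim y^{3-i}\quad(i\le2),\qquad|r|\lesssim y^{2+\beta N}.
\end{gather*}
\emph{(b)} Let $t_0=0$, $\pp\to(0,\kappa_0)$, $\eps\to0$, and $Q:=\eps^{-1}\big(H[\pp+\eps(\alpha,\mu)]-H[\pp]\big)$, the difference being taken at fixed $x$. On $\{|t|,|x|\le1\}$ the functions $Q$ and $Q_x$ are bounded, $|Q_{xxx}|\le Cy^{\beta-2}$ for $y\ge C\eps$, and $Q\to P[\alpha,\mu]$ smoothly on compact subsets of $\{x>0\}$.
\end{lemma}

\begin{proof}
We have $H_j=y^2G_j(y^\beta,y,t)$, where $G_0=\kappa$ and
\begin{align*}
G_{j+1}(\xi,y,t)&=\kappa+\frac\xi2\int_0^1(1-\tau)^2\tau^{\beta-1}F_j(\tau^\beta\xi,\tau y,t)\,d\tau,\\
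F_j(\xi,y,t)&=G_j^{-n}\Big(\dot aG_j-y\int_0^1\tau^2\partial_tG_j(\tau^\beta\xi,\tau y,t)\,d\tau\Big).
\end{align*}
By induction, $G_j$ is smooth in $(\xi,y,t,\pp)$ for small $\xi$, and $G_{j+1}-G_j$ is $\xi^{j+1}$ times a smooth function. Since $r=H^n(H_{N+1}-H_N)_{yyy}$, this proves (a).

At $\pp=(0,\kappa_0)$ we have $G_j\equiv\kappa_0$. For nearby parameters the $G_j$ are therefore smooth on $\{\xi,y\le2\}$, which gives the bounds in (b). Differentiating \eqref{picard} at $(0,\kappa_0)$, we see that the derivative $P_j$ of $H_j$ at fixed $x$ satisfies $P_0=-2\kappa_0\alpha y+\mu y^2$ and $P_{j+1}=P_0+\TT P_j$. Hence $P_N=P[\alpha,\mu]$.
\end{proof}

For $a=Vt$ and constant $\kappa$ the iteration for $G_j$ is a contraction in the supremum norm on a short interval. Its fixed point is the wave \eqref{tw}, and
\begin{equation}\label{tw_approx}
\partial_y^i(H_{\kappa,V}-H_N)=O(y^{2+\beta(N+1)-i})\quad\mbox{for}\quad i\le3.
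\end{equation}

\subsection{Expansion of solutions to the linearized equation}
\begin{lemma}\label{lem:linear}
There is $C_*=C_*(n)$ with the following property. Let $\kappa_0\in[\frac12,2]$ and let $u$ solve $u_t+\kappa_0^n(y^{2n}u_{yyy})_y=0$ in $(-1,0)\times(0,\frac12)$, with
\[
u|_{y=0}=0,\qquad\sup_t\int u_y^2+\iint y^{2n}u_{yyy}^2\le6.
\]
Then there are polynomials
\begin{equation}\label{polys}
\alpha=\sum_{jz<1+\gamma}\alpha_jt^j,\qquad\mu=\sum_{jz<\gamma}\mu_jt^j,\qquad|\alpha_j|,|\mu_j|\le C_*,
\end{equation}
such that $w:=u-P[\alpha,\mu]$ satisfies, for $\rho\le\frac1{10}$ and $-3\rho^z\le t\le0$,
\[
|w_y|\le C_*\rho^{1+\gamma'}\ \mbox{ on }(0,2\rho),\qquad|w_{yy}|+\rho|w_{yyy}|\le C_*\rho^{\gamma'}\ \mbox{ on }(\rho,2\rho).
\]
\end{lemma}

\begin{proof}
It suffices to prove uniform estimates for mollifications in time. We may thus assume that $\int\big((\partial_t^lu_y)^2+y^{2n}(\partial_t^lu_{yyy})^2\big)$ is finite for all $l$ and $t$. Then $\partial_t^lu_{yy}=O(y^{1/2-n})$, which is integrable, so that $\partial_t^lu=O(y)$. The flux $\kappa_0^ny^{2n}u_{yyy}$ equals $c(t)-Iu_t$, and $c=0$ because $y^{-2n}$ is not integrable. Therefore $\partial_t^lu_{yyy}=O(y^{\beta-1})$ and
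\begin{equation}\label{u_rep}
u=A(t)y+B(t)y^2+\TT u.
\end{equation}

Let $\zeta(y)$ be a cut-off equal to $1$ on $[0,\frac14]$, and let $\tilde u=\zeta\partial_t^lu$. This function solves the equation with a right-hand side $F$ supported in $\operatorname{supp}\zeta'$, which is bounded with all derivatives by interior parabolic regularity. By the behavior at $y=0$ just found, no boundary terms occur in
\[
\frac12\frac d{dt}\int\tilde u_y^2+\kappa_0^n\int y^{2n}\tilde u_{yyy}^2=\int F_y\tilde u_y,\qquad
\int\tilde u_{ty}^2+\frac{\kappa_0^n}2\frac d{dt}\int y^{2n}\tilde u_{yyy}^2=\int F_y\tilde u_{ty}.
\]
We use these identities alternately, with cut-offs in time, starting from the second one with $l=0$. This bounds $\int\big((\partial_t^lu_y)^2+y^{2n}(\partial_t^lu_{yyy})^2\big)$ for $t\ge-\frac12$ and every $l$. Hence $|\partial_t^lu|\le C_ly$ for $y\le\frac14$, and by \eqref{u_rep} all derivatives of $A$ and $B$ are bounded.

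Iterating \eqref{u_rep} gives $u=\sum_{j<l}\TT^j(Ay+By^2)+\TT^lu$, where $\partial_y^i\TT^lu=O(y^{1+lz-i})$ for $i\le3$. Take $l$ large, and let $-2\kappa_0\alpha$ and $\mu$ be the Taylor polynomials of $A$ and $B$ of the orders stated in \eqref{polys}. If $t$ is given degree $z$, every remaining term has degree at least $2+\gamma'$.
\end{proof}

\section{Nonlinear theory}\label{sec:nonlin}

\subsection{Main results}
Given a suitable solution $h$ and $H=H[\pp]$, we write $y=x-a(t)$, $g=h-H$, and
\[
e:=\tfrac12g_x^2+2\kappa h\ind_{\{y<0\}},\qquad\dd:=h^n\big(h_{xxx}-\ind_{\{h\le2H\}}H_{xxx}\big)^2.
\]
The \emph{excess} at scale $R$ is
\[
X(R,t_0,\pp):=\sup_{t_0-R^z\le t\le t_0}\int_{-R^z/4}^Re\,dy+\int_{t_0-R^z}^{t_0}\int_{-R^z/4}^R\dd\,dy\,dt.
\]
Behind the front the window has width comparable to $R^z\ll R$. This is the distance which the front travels in the available time.

\begin{proposition}\label{prop:improve}
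There are $\theta\in(0,\frac1{100}]$ and $R_*>0$, depending only on $n$, with the following property. Let $R\le R_*$, $|\pp|\le\frac14$, and $X(R,t_0,\pp)\le R^{3+2\gamma}$. Then there are $\alpha,\mu$ as in \eqref{polys} such that
\[
\pp':=\pp+\big(R^{1+\gamma}\alpha,\,R^\gamma\mu\big)\big(R^{-z}(t-t_0)\big)\quad\mbox{satisfies}\quad X(\theta R,t_0,\pp')\le(\theta R)^{3+2\gamma}.
\]
\end{proposition}

\begin{proposition}\label{prop:start}
Let $h_*$ be a receding profile with $\kappa_*=V_*=1$, and let $x_0$ be the right end point of a gap. If $R$ is small, depending on $h_*$, and $\|h(0)-h_*\|_{H^1}\le R^{4+2\gamma}$, then
\[
X\big(R,t_0,(x_0+t,1)\big)\le R^{3+2\gamma}\quad\mbox{for all}\quad t_0\in[R^z,2R^z].
\]
\end{proposition}

We first deduce the theorem. For this we need some elementary consequences of the bound $X(R,t_0,\pp)\le R^{3+2\gamma}$, which are Lemma~\ref{lem:basic} below in unscaled variables. With $L:=\Lambda R^{1+2\gamma/3}\ll R^z$, $\Lambda=\Lambda(n)$, and $t_0-R^z\le t\le t_0$, they read
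\begin{equation}\label{elem1}
h\lesssim L^2\ \mbox{ on }[-\tfrac{R^z}5,L],\qquad|g|\le\tfrac12H\ \mbox{ on }[L,\tfrac R2],\qquad|g|\lesssim R^{2+\gamma}\ \mbox{ on }[0,\tfrac R2],
\end{equation}
where the intervals refer to $y$, and, for any fixed $C$,
\begin{equation}\label{elem2}
\sup_t\int_{-R^z/5}^{CL}h_x^2\,dy+\int_{t_0-R^z}^{t_0}\int_{-R^z/5}^{CL}h^nh_{xxx}^2\,dy\,dt\lesssim R^{3+2\gamma}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Normalize $\kappa_*=V_*=1$. Take $R_0$ small and $\eps_0=R_0^{4+2\gamma}$. Put $R_j=\theta^jR_0$, and let $L_j$ be the corresponding value of $L$.

\subsubsection*{Step 1: The contact line}
Let $t_0\in[R_0^z,2R_0^z]$. Starting from Proposition~\ref{prop:start} and iterating Proposition~\ref{prop:improve}, we obtain parameters $\pp_j=(a_j,\kappa_j)$ with $X(R_j,t_0,\pp_j)\le R_j^{3+2\gamma}$. The coefficients change by positive powers of $R_j$, so the condition $|\pp_j|\le\frac14$ is preserved. The limits $s(t_0),\kappa(t_0),V(t_0)$ of $a_j(t_0),\kappa_j(t_0),\dot a_j(t_0)$ exist, and
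\begin{equation}\label{limits}
|a_j(t_0)-s(t_0)|\lesssim R_j^{1+\gamma},\quad|\kappa_j(t_0)-\kappa(t_0)|\lesssim R_j^\gamma,\quad|\dot a_j(t_0)-V(t_0)|\lesssim R_j^{\gamma-\beta}.
\end{equation}
By \eqref{elem1}, Lemma~\ref{lem:approx}, and $\gamma>3\beta$, the expansion (b) holds with $V$ in place of $\dot s$. Moreover,
\begin{equation}\label{nondeg}
h(t_0,s(t_0))=0,\qquad h(t_0,s(t_0)+y)\gtrsim y^2\quad\mbox{for}\quad0<y\le\tfrac14R_0.
\end{equation}

Now let $t\ge R_0^z$ lie in $[t_0-R_j^z,t_0]$, the $a_i$ still belonging to $t_0$. The intervals $[a_i(t)+L_i,\,a_i(t)+\frac12R_i]$, $i\le j$, overlap consecutively, and $h(t)>0$ on each of them. As $h(t,s(t))=0$, we get $s(t)\le a_j(t)+L_j$. Conversely, $h(t,a_j(t))\lesssim L_j^2$ and \eqref{nondeg} at time $t$ give $a_j(t)\le s(t)+CL_j$. Thus
\begin{equation}\label{track}
|s(t)-a_j(t)|\lesssim L_j.
\end{equation}
Choosing $R_j^z\sim t_0-t$ and using \eqref{limits}, we find
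\[
|s(t)-s(t_0)-V(t_0)(t-t_0)|\lesssim|t-t_0|^{1+c}\quad\mbox{for}\quad t<t_0,
\]
with some $c>0$ and uniformly in $t_0$. Hence $s$ is $C^1$ on $(R_0^z,2R_0^z]$ with $\dot s=V\in[\frac12,2]$. Also $|s(t)-x_0-t|\lesssim R_0^{1+\gamma}\ll t$. Finally, \eqref{elem2} and \eqref{nondeg} yield, for $\rho\le\frac1{10}R_0^z$,
\begin{equation}\label{flat}
\int_{s(t)-\rho}^{s(t)}h_x^2\lesssim\rho^q,\qquad\sup_{[s(t)-\rho,s(t)]}h^2\lesssim\rho^{q+1}.
\end{equation}

\subsubsection*{Step 2: The residual film decouples}
Let $d\ll R_0^z$, and let $t_1$ be a starting time with $[t_1,t_1+d]\subset(R_0^z,2R_0^z]$. Put $s_1=s(t_1)$ and $\tilde h=h\ind_{\{x<s(t)\}}$, considered on $\{x\ge s_1\}$. Then $\tilde h(t_1)=0$, and $\tilde h(t)\in H^2$ for almost every $t$.

Let $\omega(x)\ge0$ vanish for $x\le s_1$. We use \eqref{lei} with the weight $\omega(x)\zeta((s(t)-x)/\rho)$, where $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. By \eqref{flat}, the time derivative of the weight contributes $O(\rho^{q-1})$. The spatial derivatives of $\zeta$ are estimated by \eqref{cut} with $Z\lesssim\rho^{-5+(q+1)(n+2)/2}$. By \eqref{exponents} both contributions vanish as $\rho\to0$. Hence, for $t\le t_1+d$,
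\begin{equation}\label{lei_film}
\frac12\int\omega\tilde h_x^2(t)+\int_{t_1}^t\!\int\omega\tilde h^n\tilde h_{xxx}^2\le\int_{t_1}^t\!\int\tilde h^n|\tilde h_{xxx}|\big(2|\omega_x\tilde h_{xx}|+|\omega_{xx}\tilde h_x|\big).
\end{equation}

\subsubsection*{Step 3: The dry interval}
We conclude by a Stampacchia iteration, as in the theory of waiting times \cite{DGG}. Put $\xi_i=s_1+(1-2^{-i})\frac d8$ and
\[
Y_i:=\sup_{t_1\le t\le t_1+d}\int_{x>\xi_i}\tilde h_x^2+\int_{t_1}^{t_1+d}\!\!\int_{x>\xi_i}\tilde h^n\tilde h_{xxx}^2.
\]
We have $s(t)\le s_1+2d$. By \eqref{elem2} and \eqref{track}, with $t_0=t_1+d$ and $20d\le R_j^z\lesssim d$, it follows that $Y_0\lesssim d^q$. Also $\tilde h^2\le2dY_i$ for $x>\xi_i$.

Apply \eqref{lei_film} and \eqref{cut} with $\omega$ rising from $0$ to $1$ in the middle third of $(\xi_i,\xi_{i+1})$. With $\hat Y_i:=d^{1-6/n}Y_i$ we have $\int Z\,dt\lesssim32^i\,Y_i\hat Y_i^{n/2}$. Therefore
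\[
\hat Y_{i+1}\lesssim32^i\,\hat Y_i^{1+n/12}\quad\mbox{as long as}\quad\hat Y_i\le1.
\]
By \eqref{exponents}, $\hat Y_0\lesssim d^{q+1-6/n}$ is small for $d\le d_0$, where $d_0$ depends only on $n$ and $R_0$. Hence $\hat Y_i\to0$. Thus $h(t_1+d,\cdot)$ vanishes on $[s_1+\frac d8,\,s(t_1+d)]$, an interval of length at least $\frac38d$.

Let $T_1=\frac32R_0^z$ and $T_2=2R_0^z$. Every $t\in[T_1,T_2]$ has the form $t_1+d$ with a starting time $t_1$ and $d\in(\frac12d_0,d_0)$. This proves (a) with $d_*=\frac18d_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (a), a mollification of $(f-\eta)_+$ is close to $f$ for small $\eta>0$ and vanishes near the zero of $f$. Add a small multiple of a receding profile with a single short gap at that point. Since $\eta H_{\kappa,V}=H_{\eta\kappa,\eta^nV}$, the sum is a receding profile. The strictly positive functions within $H^1$-distance less than $\eps_0$ of it form the required open set.

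For (b), take a receding profile with $m$ gaps. Add a small nonnegative function that is positive on $m-1$ of them and vanishes on the last one, and apply Theorem~\ref{th:main} with $T$ small.
\end{proof}

\subsection{The structure of the solution near the contact line}
From now on we rescale by $R$ as in \S\ref{sec:approx}, so that $t\in[-1,0]$ and the excess is divided by $R^3$. Set
\[
v:=R^\beta,\qquad\eps:=R^\gamma,\qquad\ell:=\Lambda\eps^{2/3}.
\]
The symbol $o(\cdot)$ refers to $R\to0$, and $R$ is always small. By the choice of $\gamma$,
\begin{equation}\label{scales}
\eps^2\sim\ell^3,\qquad v\sim\ell^{n-1+\lambda},\qquad v^2\ell^{2+\beta}\sim\ell^{3+2\lambda},\qquad\ell^{1/2}\lesssim v\lesssim\ell^\lambda.
\end{equation}
Lemma~\ref{lem:approx}(a) now gives $\frac v2\le\dot a\le2v$, $H\sim y^2$, and
\begin{equation}\label{ref}
|H_{xxx}|\lesssim vy^{\beta-1},\quad|\partial_tH_{yy}|\lesssim v,\quad|\partial_y^i(J_H-\dot aH)|\lesssim vy^{3-i},\quad|r|\lesssim\eps^2y^2.
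\end{equation}
We work in the window $W=\{-\frac v5<y<\frac12\}$ and assume that
\begin{equation}\label{assume}
\int_We\le M\eps^2\quad\mbox{for all }t,
\end{equation}
where $M=M(n)\ge1$ will be fixed in \S\ref{sec:proofs}. We put $D(t):=\ell^3+\int_W\dd$. In this subsection $t$ is a fixed time with $h(t)\in H^2$ and $D(t)<\infty$, and all functions are written as functions of $y$.

\begin{lemma}\label{lem:basic}
If $\Lambda=\Lambda(M)$ is large, the following holds in $W$ for any fixed $C$.
\begin{enumerate}
\item[(a)] We have $|g|\lesssim\eps^{4/3}+\eps y_+^{1/2}$. In particular, $h\lesssim\ell^2$ for $y\le C\ell$, and $|g|\le\frac12H$ for $y\ge\ell$. This part holds at all times.
\item[(b)] For $y\ge\ell$ we have $\dd=h^ng_{xxx}^2$. For $y\le C\ell$, each of $\dd$ and $h^nh_{xxx}^2$ is at most twice the other, plus a function with integral $\lesssim\ell^{3+2\lambda}$.
\item[(c)] For $y\ge\ell$ we have $|g_x|\lesssim D^{1/2}$ and $|g_{xx}|\lesssim D^{1/2}y^{1/2-n}$.
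\end{enumerate}
\end{lemma}

\begin{proof}
On $U=(-\frac v5,0)$ we use
\begin{equation}\label{GN}
\sup_Uh\lesssim\Big(\int_Uh\int_Uh_x^2\Big)^{1/3}+|U|^{-1}\int_Uh.
\end{equation}
For $y>0$ we use $\int g_x^2\le2M\eps^2$. This gives the first bound in (a), with a constant independent of $\Lambda$, and the rest of (a) follows. Part (b) holds because $\int_0^{C\ell}H^nH_{xxx}^2\lesssim v^2\ell^{2+\beta}$. For (c), interpolation bounds $|g_x|+|g_{xx}|$ by $CD^{1/2}$ on $(\frac14,\frac12)$. We then integrate towards the front, using $\int_y^{1/2}|g_{xxx}|\lesssim D^{1/2}y^{1/2-n}$ and $n<\frac32$.
\end{proof}

The next lemma is the rigorous counterpart of the failure of the Landau--Levich relation.

\begin{lemma}\label{lem:neck}
There is $c_0>0$ with the following property. If $D\le c_0\ell^2$, then there is $y_1\in(-C\ell,\ell)$ such that
\[
h_x\ge0\quad\mbox{and}\quad|h_{xx}-2\kappa|\le\ell^{\beta/4}\quad\mbox{on }(y_1,\ell],\qquad h(y_1)+\sigma[h](y_1)_+\lesssim\ell^{\beta/2}D.
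\]
Without any restriction on $D$,
\begin{equation}\label{sigma_bound}
\sigma[h](\ell)\lesssim D+\ell^{1+\beta/2}D^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta=\ell^{\beta/4}$. By Lemma~\ref{lem:basic}(c) and \eqref{ref}, we have $h_x(\ell)>0$ if $c_0$ is small, and $|h_{xx}(\ell)-2\kappa|\le C\ell^{\beta/2}\le\frac\eta2$. Let $(y_0,\ell]\subset W$ be the maximal interval on which $h>0$ and $|h_{xx}-2\kappa|<\eta$. There $h_{xx}\ge\frac12$ and $0\le h\lesssim\ell^2$, so the length of this interval is at most $C\ell\ll v$. Hence $h(y_0)=0$ or $|h_{xx}(y_0)-2\kappa|=\eta$.

Let $y_1$ minimize $h$ on $[y_0,\ell]$, and put $\tau=h(y_1)$. If $\tau=0$, then $\sigma[h](y_1)=0$ and we are done. Otherwise $h\ge\tau+\frac14(y-y_1)^2$ on $[y_0,\ell]$ by convexity, so that
\[
\frac\eta2\le\int_{y_0}^\ell|h_{xxx}|\lesssim D^{1/2}\Big(\int_{y_0}^\ell h^{-n}\Big)^{1/2}\lesssim D^{1/2}\tau^{1/4-n/2}.
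\]
Since $\frac2{2n-1}=1+\frac\beta{2n-1}$ and $D\le\ell^2$, we obtain
\[
\tau\lesssim(D\ell^{-\beta/2})^{\frac2{2n-1}}\le D\,\ell^{\frac\beta{2n-1}}\le\ell^{\beta/2}D.
\]
Moreover, $\sigma[h](y_1)\le\tau h_{xx}(y_1)\lesssim\tau$.

If $D\le c_0\ell^2$, then \eqref{sigma_bound} follows from \eqref{stress} on $(y_1,\ell)$, where $\int h^{2-n}\lesssim\ell^{2+\beta}$. If $D>c_0\ell^2$, then Lemma~\ref{lem:basic} gives $\sigma[h](\ell)\le hh_{xx}\lesssim\ell^2+\ell^{5/2-n}D^{1/2}$, which is again \eqref{sigma_bound}.
\end{proof}

We call a time \emph{good} if $D\le\ell^{5/2}$. At such times the gradient part of the relative energy cannot concentrate near or behind the front.

\begin{lemma}\label{lem:good}
At a good time, $|y_1|\lesssim\ell^{1+\beta/8}$ and
\[
\int_{-v/10}^\ell g_x^2\lesssim\ell^{3+\beta/24},\qquad\sup_{[-v/10,0]}h\lesssim\ell^{2+\beta/72}.
\]
\end{lemma}

\begin{proof}
We have $h(y_1)\le\tau:=\ell^{5/2}$. Let $\vartheta=h_x(y_1)$, so that $0\le\vartheta\lesssim\ell$. On $(y_1,y_1+\vartheta)$ we have $0<h_{xx}<5$, by Lemmas~\ref{lem:neck} and~\ref{lem:basic}(c). Hence $h_x\ge\vartheta$ and $h\le\tau+6\vartheta(y-y_1)$ there. If $\vartheta^2\ge\tau$, then \eqref{bernis} on intervals of length $\sim\ell$ gives
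\[
\vartheta^5\tau^{n-3}\lesssim\int_{y_1}^{y_1+\tau/\vartheta}h^{n-4}h_x^6\lesssim D+\ell^{2n-1}\lesssim\ell^{2n-1}.
\]
In either case $\vartheta\lesssim\ell^{9/8}$. Now
\[
h_x=\vartheta+2\kappa(y-y_1)+O(\ell^{1+\beta/4})\ \mbox{ on }[y_1,\ell],\qquad h_x(\ell)=2\kappa\ell+O(\ell^{1+\beta}+\ell^{5/4}).
\]
It follows that $|y_1|\le\varrho:=C\ell^{1+\beta/8}$, that $|g_x|\lesssim\varrho$ on $[y_1,\ell]$, and that $h\lesssim\varrho^2$ on $[\varrho,2\varrho]$.

We apply \eqref{bernis} again, with $U'=(-\frac v{10},\varrho)$ and $U=(-\frac v5,2\varrho)$. By \eqref{scales},
\[
\int_{U'}h^{n-4}h_x^6\lesssim D+v^{-5}\ell^{2n+4}+\varrho^{2n-1}\lesssim\varrho^{2n-1}.
\]
Since $\int_{U'}h\lesssim\ell^3$ and $h\lesssim\ell^2$ on $U'$, H\"older's inequality gives
\[
\int_{U'}h_x^2\lesssim\varrho^{\frac{2n-1}3}\Big(\int_{U'}h^{2-n/2}\Big)^{2/3}\lesssim\varrho^{\frac{2n-1}3}\ell^{\frac{2(5-n)}3}\lesssim\ell^{3+\beta/24}.
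\]
Together with $\int_0^\varrho H_x^2+\int_\varrho^\ell g_x^2\lesssim\ell\varrho^2$, this proves the first estimate. The second follows from \eqref{GN}.
\end{proof}

\subsection{Transport of the residual film}
In this subsection we assume \eqref{assume} and $\int_{-1}^0D\,dt\lesssim\eps^2$.

\begin{lemma}\label{lem:flux}
For each $t$ in a subinterval of $[-1,0]$, let $\psi(t,\cdot)$ be a function on $\{y\le0\}$ that vanishes for $y\le-\frac v{10}$ and equals a nonnegative constant near $y=0$. Suppose that $|\partial_y^i\psi|\le C_\psi v^{-i}$ for $i\le2$, with $C_\psi$ independent of $R$. Then
\[
\int\Big(\int_{y<0}\psi J\,dy\Big)_+dt=o(v\eps^2).
\]
\end{lemma}

\begin{proof}
Constants may depend on $C_\psi$. Note that $v\eps^2\sim\ell^{n+2+\lambda}$. At every time,
\begin{equation}\label{fluxCS}
\int_{-v/10}^0|J|\lesssim\Big(\sup_{[-v/10,0]}h\Big)^{\frac{n-1}2}\ell^{3/2}D^{1/2}.
\end{equation}
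The times that are not good have measure $\lesssim\ell^{1/2}$. By the Cauchy--Schwarz inequality they contribute $O(\ell^{n+2+1/4})$. If $n>1$, then by \eqref{fluxCS} and Lemma~\ref{lem:good} the good times contribute $O(\ell^{n+2+(n-1)\beta/144})$. Both bounds suffice, by the choice of $\lambda$.

If $n=1$, then $J=\sigma[h]_x$ and $\sigma[h]=(hh_x)_x-\frac32h_x^2$. Hence
\[
\int_{y<0}\psi J=\psi(0)\,\sigma[h](0)+\int_{y<0}\Big(\frac32\psi_xh_x^2+\psi_{xx}hh_x\Big).
\]
At a good time the last integral is $O(v^{-1}\ell^{3+1/24}+v^{-2}\ell^4)$. Using \eqref{stress} between $y_1$ and $0$, and Lemmas~\ref{lem:neck} and~\ref{lem:good}, we get
\[
\sigma[h](0)\lesssim\ell^{1/2}D+D^{1/2}\big(|y_1|\ell^2\big)^{1/2}\lesssim\ell^{1/2}D+\ell^{3/2+1/16}D^{1/2}.
\]
The time integral of the right-hand side is $O(\ell^{3+1/16})$. Since $v\sim\ell^\lambda$ and $\lambda<\frac1{100}$, all these terms are $o(v\ell^3)$.
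\end{proof}

\begin{lemma}\label{lem:sweep}
For every fixed $\delta\in(0,\frac1{100})$,
\[
\int_{-1}^0\int_{-\delta v}^0h\,dy\,dt\le\big(C\delta+o(1)\big)\eps^2.
\]
\end{lemma}

\begin{proof}
Choose $\phi$ smooth on $(-\infty,0]$ and vanishing outside $(-\frac1{10},0)$, with $\phi'=-1$ on $[-\delta,0)$, $0\le\phi\le2\delta$, and $\phi'\le C\delta$. Testing $h_t+J_x=0$ with the Lipschitz function $\phi(y/v)$ gives
\[
\int_{-1}^0\frac{\dot a}v\int(-\phi')h=\Big[\int\phi h\Big]_{-1}^0+\frac1v\int_{-1}^0\!\int_{y<0}(-\phi')J.
\]
As $\frac12\le\dot a/v\le2$, the left-hand side is at least $\frac12\int_{-1}^0\int_{-\delta v}^0h-C\delta\eps^2$. The first term on the right is at most $C\delta\eps^2$. The second is at most $o(\eps^2)$ by Lemma~\ref{lem:flux}.
\end{proof}

\subsection{The relative energy inequality}
Let $k(t):=H_{xx}|_{y=\ell}$. By \eqref{ref}, $k=2\kappa+O(v\ell^\beta)$ and $|\dot k|\lesssim v$.

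\begin{lemma}\label{lem:rel}
Assume \eqref{assume}, and let $t_1$ be a starting time. Let $\omega=\omega(x)\in[0,1]$ be smooth, and suppose that for $t\in[t_1,t_2]$ it is supported in $W$ and equals $1$ on $\{|y|\le2\ell\}$. Then
\[
\Big[\int\omega e\Big]_{t_1}^{t_2}+\frac12\int_{t_1}^{t_2}\!\!\int\omega\dd\le\int_{t_1}^{t_2}(\mathcal C_++\mathcal C_-)\,dt+C\ell^\lambda\Big(\ell^3+\int_{t_1}^{t_2}D\,dt\Big),
\]
where
\[
\mathcal C_+=-\int_{y>\ell}(J-J_H)(2\omega_xg_{xx}+\omega_{xx}g_x),\qquad\mathcal C_-=\int_{y<0}J\,(k\omega_x-2\omega_xh_{xx}-\omega_{xx}h_x).
\]
\end{lemma}

\begin{proof}
Let $K=H_{xx}$ for $y\ge\ell$ and $K=k$ for $y<\ell$. Put $\tilde e=\frac12g_x^2+(K-H_{xx})g$, where $H_{xx}=0$ for $y<0$. Then $\int\omega|\tilde e-e|\lesssim v\ell^{3+\beta}$, so it suffices to treat $\tilde e$. With the Lipschitz function $\phi=\omega K+\omega_xH_x$, an integration by parts gives
\[
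\int\omega\tilde e=\frac12\int\omega(h_x^2-H_x^2)+\int\phi g.
\]
We use \eqref{lei} for $h$, the corresponding identity for $H$, and $g_t+(J-J_H)_x=0$. No boundary terms arise at $y=0$, where $J_H=O(y^2)$. In integrated form we obtain
\begin{equation}\label{rel0}
\frac d{dt}\int\omega\tilde e\le-\int J(\omega h_x)_{xx}+\int_{y>0}J_H(\omega H_x)_{xx}+\int\phi_x(J-J_H)+\int\phi_tg.
\end{equation}

\subsubsection*{The region $y<\ell$}
Here $\phi=k\omega$. The contribution to \eqref{rel0} is
\[
-\int_{y<\ell}\omega h^nh_{xxx}^2+\mathcal C_-+\int_0^\ell J_HH_{xxx}+\dot k\int_{y<\ell}\omega g.
\]
The last two terms are $O(v^2\ell^{2+\beta}+v\ell^3)$. By Lemma~\ref{lem:basic}(b) and \eqref{scales}, the total is at most $-\frac12\int_{y<\ell}\omega\dd+\mathcal C_-+C\ell^{3+\lambda}$.

\subsubsection*{The region $y>\ell$}
Here $\phi=(\omega H_x)_x$ and $\phi_t=-(\omega J_{H,xx})_x$. After three integrations by parts, the contribution becomes
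\[
-\int_{y>\ell}\omega(J-J_H)g_{xxx}+\mathcal C_++\mathcal B,\qquad\mathcal B:=\big(J_{H,xx}\,g-J_{H,x}\,g_x+J_H\,g_{xx}\big)\big|_{y=\ell}.
\]
We have
\begin{equation}\label{fluxdiff}
J-J_H=h^ng_{xxx}+f,\qquad f=(h^n-H^n)H_{xxx}-r,\qquad|f|\lesssim v|g|+|r|.
\end{equation}
By Young's inequality, the first term is at most $-\frac12\int_{y>\ell}\omega\dd+C\int_{y>\ell}\omega y^{-2n}f^2$. Lemma~\ref{lem:basic} gives $|g|\lesssim\ell^2+D^{1/2}y$. Therefore
\[
\int_{y>\ell}\omega y^{-2n}f^2\lesssim v^2(\ell^{2+\beta}+D)+\eps^4\lesssim\ell^\lambda D.
\]

\subsubsection*{The boundary term}
By \eqref{ref} and Lemma~\ref{lem:basic}, replacing $J_H$ by $\dot aH$ in $\mathcal B$ causes an error $O(vD)$. At $y=\ell$ we have
\[
H_{xx}g-H_xg_x+Hg_{xx}=\sigma[h]-\sigma[H]-gg_{xx}+\tfrac12g_x^2,
\]
where $|\sigma[H]|\lesssim v\ell^{2+\beta}$, $|gg_{xx}|\lesssim\ell^{1+\beta/2}D^{1/2}$, and $g_x^2\lesssim D$. Since $0<\dot a\le2v$, the one-sided bound \eqref{sigma_bound} is what is needed. It gives
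\[
\mathcal B\lesssim vD+v\ell^{1+\beta/2}D^{1/2}+v^2\ell^{2+\beta}\lesssim\ell^\lambda D,
\]
because $v\ell^{1+\beta/2}\sim\ell^{3/2+\lambda}$ and $D\ge\ell^3$.
\end{proof}

\subsection{Proofs of the main propositions}\label{sec:proofs}

\begin{proof}[Proof of Proposition~\ref{prop:improve}]
The number $\theta$ will be chosen at the end in terms of $C_*$ and $n$. Suppose that the assertion fails along a sequence $R\to0$. We rescale and pass to subsequences, so that $\pp\to(0,\kappa_0)$ and the excess is at most $\eps^2$.

\subsubsection*{Step 1: The linear limit}
By Lemma~\ref{lem:basic} and \eqref{fluxdiff}, $g/\eps$ is bounded in $L^\infty H^1$. On compact subsets of $\{x>0\}$ it is also bounded in $L^2H^3$, its time derivative is bounded in $L^2H^{-1}$, and $f/\eps\to0$. Hence $g/\eps\to u$ locally uniformly in $[-1,0]\times(0,\frac12)$, strongly in $L^2H^2_{\rm loc}$, and weakly in $L^2H^3_{\rm loc}$. The bound $|g|/\eps\lesssim\eps^{1/3}+y^{1/2}$ shows that $u|_{y=0}=0$. Thus $u$ satisfies the hypotheses of Lemma~\ref{lem:linear}. Let $\alpha,\mu,w$ be given by that lemma.

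\subsubsection*{Step 2: The new reference}
In rescaled variables $\pp'=\pp+\eps(\alpha,\mu)$, and we mark the corresponding quantities by a prime. By Lemma~\ref{lem:approx}(b), $g'/\eps\to w$ in the same topologies.

The two fronts are at distance $O(\eps)$, and $h$ has mass $O(\eps\ell^2)=o(\eps^2)$ between them. Hence $H'$ satisfies \eqref{assume} with a constant $M$ depending only on $C_*$ and $n$. This fixes $M$ and $\Lambda$. By Lemma~\ref{lem:basic}(b) and the bound on $Q_{xxx}$, for which $\int y^{2n}y^{2\beta-4}\,dy<\infty$, we also have $\int D'\,dt\lesssim\eps^2$. So all the preceding lemmas apply to $H'$. From now on $y=x-a'(t)$.

\subsubsection*{Step 3: A time at which the relative energy is small}
Fix $\delta\in(0,\frac1{100})$. By Lemma~\ref{lem:sweep} and Chebyshev's inequality, there is a starting time $t_1\in(-3\theta^z,-2\theta^z)$ with $h(t_1)\in H^2$ and
\[
D'(t_1)\le C_\theta\eps^2,\qquad\int_{-\delta v}^0h(t_1)\,dy\le\big(C_\theta\delta+o(1)\big)\eps^2.
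\]
This time is good, so Lemma~\ref{lem:good} gives $\int_{-\delta v}^\ell(g'_x)^2=o(\eps^2)$. By Lemma~\ref{lem:basic}(c), $g'_x(t_1)/\eps$ is bounded on $\{y\ge\ell\}$ and equicontinuous on compact subsets of $\{y>0\}$. Dominated convergence and Lemma~\ref{lem:linear} give
\begin{equation}\label{small_t1}
\limsup\ \eps^{-2}\int_{-\delta v}^{2\theta}e'(t_1)\,dy\le C_*^2\theta^{3+2\gamma'}+C_\theta\delta.
\end{equation}

\subsubsection*{Step 4: Propagation}
Let $\omega(x)$ rise from $0$ to $1$ on $[a'(t_1)-\delta v,\,a'(t_1)-\frac12\delta v]$ and fall back to $0$ on $[\frac32\theta,\frac74\theta]$. For $t\in[t_1,0]$, the first layer stays in $\{-\frac v{10}<y<0\}$, since $6\theta^z+\delta<\frac1{10}$. For $t\ge-\theta^z$ the front has moved by at least $\frac12v\theta^z$ since time $t_1$. Hence $\omega=1$ on the new window $\{-\frac14v\theta^z<y<\theta\}$.

Apply Lemma~\ref{lem:rel} to $H'$, with any $t_2\in[-\theta^z,0]$ that may depend on $R$. The first term of $\mathcal C_-$ contributes at most $o(\eps^2)$, by Lemma~\ref{lem:flux} with $\psi=v\omega_x$. The other two contribute $o(\eps^2)$ by \eqref{cut}, because $Z\le C_\delta v^{-5}\ell^{2n+4}\lesssim C_\delta\ell^{7/2}$.

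In $\eps^{-2}\int\mathcal C_+\,dt$ the first factor converges weakly in $L^2$ and the second strongly. After passing to a subsequence along which $t_1$ and $t_2$ converge, the limit is bounded by
\[
C\int_{-3\theta^z}^0\int_\theta^{2\theta}y^{2n}|w_{yyy}|\big(\theta^{-1}|w_{yy}|+\theta^{-2}|w_y|\big)\lesssim C_*^2\theta^{3+2\gamma'}.
\]
Combining this with \eqref{small_t1} and letting $\delta\to0$, we obtain in the original variables
\[
\limsup\ R^{-3-2\gamma}X(\theta R,t_0,\pp')\le C\,C_*^2\,\theta^{3+2\gamma'},
\]
with $C$ independent of $\theta$. Since $\gamma'>\gamma$, we can fix $\theta$ so that the right-hand side is at most $\frac12\theta^{3+2\gamma}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:start}]
Here constants may depend on $h_*$.

\subsubsection*{Step 1: A global reference}
On $\{h_*>0\}$, equation \eqref{tfe} determines the formal Taylor series in $t$ of the flux. Let $\bar J$ be its truncation at a high order $N'$. Near the end points of the gaps we replace $\bar J$, by means of a fixed partition of unity, by the flux of the exact traveling waves. Put $\bar H=h_*-\partial_x\int_0^t\bar J$.

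For small $t$, the function $\bar H$ coincides with the traveling waves near its contact points and is smooth and positive in between. Since the waves are exact solutions, the residual $r=\bar J-\bar H^n\bar H_{xxx}$ vanishes near the contact points and is $O(t^{N'})$ elsewhere.

Rescale by $R$ with $t_0=0$, consider $t\in[0,2]$, and let $y$ be the distance to $\{\bar H=0\}$. Then $\bar H\sim y^2$ and $|\bar H_{xxx}|\lesssim vy^{\beta-1}$ everywhere. The remaining bounds in \eqref{ref} hold near the contact points, and $\int y^{-2n}r^2\lesssim\eps^4$ if $N'$ is large. Define $g$, $e=\frac12g_x^2+2h\ind_{\{\bar H=0\}}$, $\dd$, and $D=\ell^3+\int\dd$ with respect to $\bar H$, on the whole rescaled circle.

\subsubsection*{Step 2: Stability}
Suppose that $\int e\le\eps^2$ on $[0,t)$. Then Lemmas~\ref{lem:basic} and~\ref{lem:neck} hold at every contact point, after a reflection if necessary, and $|g|\le\frac12\bar H$ wherever $y\ge\ell$.

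We repeat the proof of Lemma~\ref{lem:rel} with $\omega\equiv1$, taking $K$ constant on the $\ell$-neighborhood of each gap. The values of $k$ at the two ends of a gap agree by symmetry. There are no cut-off terms, and there is one boundary term $\mathcal B$ for each contact point. The only new contribution is $v^2\int_{y>1/2}y^{-2n}g^2$. It is $O(v^2\eps^2)$ by Hardy's inequality, since $n\ge1$. Absorbing $C\ell^\lambda\iint\dd$, we get
\begin{equation}\label{stab}
\int e(t)+\frac14\int_0^t\!\!\int\dd\le\int e(0)+C\ell^{3+\lambda}=o(\eps^2).
\end{equation}
Here we used $\int e(0)\lesssim R^{-3}R^{4+2\gamma}=R\eps^2$.

The assumption $\int e\le\eps^2$ can be continued beyond $t$. Indeed, $\int e-\frac12\int h_x^2$ is continuous in time. Also $\int h_x^2$ is at all later times bounded by its value at a starting time just before or equal to $t$, at which \eqref{stab} holds. Thus \eqref{stab} is valid on $[0,2]$.

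Finally, by \eqref{tw_approx}, on $\{y\le1\}$ the rescaled traveling wave differs from $H[(x_0+t,1)]$ by $o(\eps)$ in $H^1$. Their third derivatives differ by $o(\eps)\,y^{\beta-1}$. Together with Lemma~\ref{lem:basic}(b), estimate \eqref{stab} therefore gives $X=o(R^{3+2\gamma})$ in the original variables, uniformly for $t_0\in[R^z,2R^z]$.
\end{proof}

\end{document}
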